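\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand\bC{\mathbb C}
\newcommand\bR{\mathbb R}
\newcommand\bZ{\mathbb Z}
\newcommand\CA{\mathcal A}
\newcommand\CC{\mathcal C}
\newcommand\CE{\mathcal E}
\newcommand\CF{\mathcal F}
\newcommand\CH{\mathcal H}
\newcommand\CK{\mathcal K}
\newcommand\CM{\mathcal M}
\newcommand\CS{\mathcal S}
\newcommand\fa{\mathfrak a}
\newcommand\fc{\mathfrak c}
\newcommand\fm{\mathfrak m}
\newcommand\fn{\mathfrak n}
\newcommand\bW{\mathbf W}
\newcommand\one{\mathbf 1}
\newcommand\SL{\mathsf{SL}}
\newcommand\PGL{\mathsf{PGL}}
\newcommand\Sk{\mathsf{Sk}}
\newcommand\SN{\mathsf{SN}}
\newcommand\res{\mathsf{res}}
\newcommand\ind{\mathsf{ind}}
\newcommand\ev{\mathsf{ev}}
\newcommand\re{\operatorname{re}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\tr{\operatorname{tr}}
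\newcommand\Exp{\operatorname{Exp}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\codim{\operatorname{codim}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The $\SL(N)$ skein module of a surface times a circle]{Elliptic pairs and the $\SL(N)$ skein module of a surface times a circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the dimension of the generic $\SL(N)$ skein module of $\Sigma_g\times S^1$, for every $N$ and every genus $g$, in terms of the Kac polynomials of one-vertex quivers. The formula contains the results of Detcherry--Wolff ($N=2$) and Gunningham--Jordan--Vazirani ($g=1$), and it disproves a formula predicted by Pei. The method has parallels with Ciubotaru's treatment of elliptic unipotent representations of $p$-adic groups by elliptic pairs and parahoric restriction.
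\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $\Sigma=\Sigma_g$ be a closed connected oriented surface of genus $g\ge 1$ and let $N\ge 2$. Let $\CA$ be the ribbon category of finite-dimensional $U_q(\mathfrak{sl}_N)$-modules of type $1$, normalised so that the vector representation $V$ has dimension $[N]=(q^N-q^{-N})/(q-q^{-1})$. The skein module $\Sk_N(M)$ of an oriented $3$-manifold $M$ is the $\bC$-span of the $\CA$-coloured ribbon graphs in $M$, modulo the relations which hold in balls. If $M$ is closed and $q$ is transcendental, its dimension is finite \cite{GJS} and does not depend on $q$. We fix a transcendental real number $q>1$ and use its positive roots.

The dimension for $M=\Sigma_g\times S^1$ is known in two families. For $N=2$ it is $2^{2g+1}+2g-1$; the lower bound is due to Gilmer and Masbaum \cite{GM} and the upper bound to Detcherry and Wolff \cite{DW}. (They use the Kauffman bracket, which gives an isomorphic space by \cite{Ba}.) For $g=1$ and all $N$, it was computed by Gunningham, Jordan and Vazirani \cite{GJV}. As far as we know, no value with $N\ge3$ and $g\ge 2$ has been determined. Pei \cite{Pe} has derived a general prediction from supersymmetric gauge theory, whose first new case is the following.

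\begin{conjecture}[{\cite[\S1]{Pe}}]\label{conj}
$\dim\Sk_3(\Sigma_g\times S^1)=3^{2g+1}+3(2g+1)(g-1)+1+\delta_{g,1}$.
\end{conjecture}

We determine the dimension for all $N$ and $g$. Let $A_{g,n}(u)$ be the Kac polynomial which counts the absolutely indecomposable $n$-dimensional representations over $\mathbb F_u$ of the quiver with one vertex and $g$ loops. All that we need about it is Hua's formula \cite{Hua}:
\begin{equation}\label{e:hua}
\sum_{\mu}\frac{v^{(1-g)\sum_i\mu_i^2}}{\prod_i (v)_{\mu_i-\mu_{i+1}}}\,z^{|\mu|}=\Exp\Big(\sum_{n\ge1}\frac{v\,A_{g,n}(v^{-1})}{1-v}\,z^n\Big).
\end{equation}
Here $\mu$ runs over all partitions, $(v)_k=(1-v)\cdots(1-v^k)$, and $\Exp(\sum c_{i,n}v^iz^n)=\prod(1-v^iz^n)^{-c_{i,n}}$. Put $a_n(g)=A_{g,n}(1)$. This is a polynomial in $g$ \cite{HR}, for instance
\[
a_1=1,\qquad a_2=g,\qquad a_3=2g^2-g,\qquad a_4=32\tbinom g3+20\tbinom g2+g.
\]
Let $J_k(d)$ be the number of surjective homomorphisms $\bZ^k\to\bZ/d$, and let $g_d=d(g-1)+1$ be the genus of a connected $d$-fold cover of $\Sigma_g$. Write $m_n(\lambda)$ for the number of parts of a partition $\lambda$ which are equal to $n$.

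\begin{theorem}\label{t:main}
For all $N\ge2$ and $g\ge1$,
\begin{equation}\label{e:main}
\dim\Sk_N(\Sigma_g\times S^1)=\sum_{d\mid N}d\,J_{2g}(d)\sum_{\lambda\vdash N/d}\gcd(\lambda)\prod_{n\ge1}\binom{a_n(g_d)+m_n(\lambda)-1}{m_n(\lambda)}.
\end{equation}
\end{theorem}

\begin{corollary}\label{c:sl3}
$\dim\Sk_3(\Sigma_g\times S^1)=3^{2g+1}+6g^2-2g-2$. For every $g\ge2$ this exceeds the value in Conjecture \ref{conj} by $g$.
\end{corollary}

The proof has parallels with \cite{Ci}, from which we adapt the notion of an elliptic pair, although no theorem about $p$-adic groups is used. In that paper one discards everything that is parabolically induced, labels what remains by commuting pairs $(s,h)$ which centralise no torus, and tests the resulting classes on parahoric subgroups. For skeins, let $T$ be the diagonal torus of $\SL(N)$, $T_c$ its compact form, $\fa=\{x\in\bR^N\mid\sum x_i=0\}$, and $P\subset\fa$ the weight lattice. Each $t\in T$ is uniquely $s\,q^{2x}$ with $s\in T_c$ and $x\in\fa$. The quotient $T_c^\vee=\fa/P$ is the compact diagonal torus of $\PGL(N)$, so
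\begin{equation}\label{e:pairs}
T/q^{2P}=T_c\times T_c^\vee,\qquad t\mapsto (s,h),\quad h=\exp(2\pi i x).
\end{equation}

\begin{definition}
A pair $(s,h)\in T_c\times T_c^\vee$ is \emph{elliptic} if its stabiliser in $S_N$ centralises no nontrivial subtorus of $T$.
\end{definition}

In an elliptic pair, $s$ is central and $h$ consists of $N/d$ copies of $(1,\zeta,\dots,\zeta^{d-1})$, with $\zeta$ of order $d$. Together with the $d$-cycle which fixes it, $h$ is the elliptic pair of $\PGL(d)$ from \cite[\S2.2]{Ci}. The elliptic pairs are the zero-dimensional members of a family of \emph{flats} $C$. We attach an elliptic space $\CE_C$ to each flat and prove that
\begin{equation}\label{e:decomp}
\Sk_N(\Sigma\times S^1)\cong\bigoplus_C(\CE_C)_{D_C},
\end{equation}
where $C$ runs over the flats up to conjugacy, $D_C$ is the stabiliser of $C$, and the subscript denotes coinvariants. The Kac polynomials then appear as the graded dimensions of the elliptic spaces of the symmetric groups (Corollary \ref{c:kac}).

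\smallskip

Several other ideas are borrowed. The description of annular skeins by Soergel bimodules in section \ref{s:annular} is a version of the quantum Satake equivalences of Elias \cite{El} and Cautis--Kamnitzer \cite{CK}, see also \cite{EE}. We need it with its pivotal structure, so we give a proof, in the spirit of \cite{BK}. Lemma \ref{l:local} is the familiar reduction to integral Weyl groups, as in \cite{LY}. Generation by parahoric pieces is known for cocentres of affine Hecke algebras and categories \cite{CH,LNY}, and skeins are detected by rational functions already in \cite{GM}. The main results that we quote are (\ref{e:hua}), two theorems of Joseph and Letzter \cite{JL1,JL2}, a spanning set for annular tangles \cite{BSW}, Rouquier's braid relations \cite{Ro}, and Williamson's categorification of the Schur algebroid \cite{Wi}. Each is stated where it is used. The calculation in section \ref{s:sym} is special to type $A$, and we do not treat other types.

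\section{Nets on surfaces}

\subsection{The spaces $\SN(\CK)$} Let $\CK$ be a $\bC$-linear pivotal bicategory; a pivotal category is the case of one object. A \emph{net} is a finite graph embedded in $\Sigma$, whose regions are coloured by objects, edges by $1$-morphisms, and vertices by $2$-morphisms. Let $\SN(\CK)=\SN(\CK,\Sigma)$ be the span of the nets modulo the relations which hold in discs \cite{Ki,FSY}. Adjoining direct sums and summands to $\CK$ does not change this space, and we do so tacitly.

A \emph{bubble} is a circle with one vertex which bounds a disc. It evaluates to an element of $\End(\one_o)$, where $o$ is its outer colour. For a nonempty finite set $\Pi\subset\Sigma$, define $\SN(\CK;\Pi,o)$ by using only nets and discs which avoid $\Pi$, and requiring the points of $\Pi$ to have colour $o$.

\begin{lemma}\label{l:morita}
Let $o$ be an object of $\CK$.
\begin{enumerate}
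\item $\SN(\CK;\Pi,o)=\SN(\CK(o,o);\Pi,o)$. A net with a region of colour $o$ is a combination of nets in $\CK(o,o)$ with one vertex, $2g$ edges and one region.
\item If for each object $o'$ the identity of $\one_{o'}$ is a sum of bubbles with inner colour $o$, then $\SN(\CK(o,o))\to\SN(\CK)$ is bijective.
\item Let $B\in\CK(o,o')$ be invertible, with both dimensions equal to $\pm1$. A net in $\CK(o',o')$ and its image under $B\otimes-\otimes B^*$ have the same class in $\SN(\CK)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Cut $\Sigma$ into polygons with vertex set $\Pi$. The space is spanned by the choices of a $1$-morphism for each side and a $2$-morphism for each polygon, and the relations move a $2$-morphism across a side. All these data lie in $\CK(o,o)$.

(2) Given a net, choose a point $p$ off it and insert the bubbles around $p$. By (1) this gives an element of $\SN(\CK(o,o))$. It does not change if we also insert bubbles around a second point $p'$, because they can be evaluated once $p'$ is forgotten. So it is independent of all choices. Since $p$ may be taken outside any given disc, we have constructed an inverse.

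(3) Add identity edges so that the regions are discs, place a $B$-circle in each region, and push it to the boundary. The result is the conjugate net, up to one factor $\dim B$ for each vertex, edge and region. The product of these factors is $(\pm1)^{\chi(\Sigma)}=1$.
\end{proof}

\subsection{Signs and covers} Let $\CC,\CC'$ be additive pivotal categories. The homotopy category $K^b(\CC)$ is pivotal, with the Koszul sign rule.

\begin{lemma}\label{l:signs}
\begin{enumerate}
\item The map $\SN(\CC)\to\SN(K^b(\CC))$ is injective.
\item If $\CC$ is $\bZ/2$-graded, changing the sign of the pivotal structure on odd objects does not change $\SN(\CC)$. The isomorphism commutes with graded pivotal functors.
\end{enumerate}
\end{lemma}

\begin{proof}
A net in the category $\mathsf{sVec}$ of super vector spaces can be evaluated on any oriented surface, by contracting along the edges. This defines a map $\SN(\CC\boxtimes\mathsf{sVec})\to\SN(\CC)$. The modified category in (2) is the subcategory in which odd objects are paired with the odd line. On it the map multiplies each net by a sign, and the same signs give the inverse.

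For (1), apply the map to a net of complexes, forgetting the differentials. Suppose one vertex is null-homotopic, equal to $[d,\psi]$. The other vertices are chain maps. So the value is a sum, over all half-edges, of the net with $\psi$ at that vertex and $d$ inserted on the half-edge. The two halves of each edge cancel. Hence the map is defined on $\SN(K^b(\CC))$, and it is a left inverse.
\end{proof}

\begin{lemma}\label{l:covers}
\begin{enumerate}
\item Let $\CC=\bigoplus_{\gamma\in\Gamma}\CC_\gamma$ be graded by a group, with an invertible object of dimensions $\pm1$ in each degree. Then $\SN(\CC)$ is a direct sum indexed by the principal $\Gamma$-covers of $\Sigma$, and the summand of the trivial cover is $\SN(\CC_1)_\Gamma$.
\item $\SN(\CC\boxtimes\CC')=\SN(\CC)\otimes\SN(\CC')$.
\item Let $\Sigma_\phi$ be the cover defined by $\phi:\pi_1\Sigma\to\bZ/d$. If $\bZ/d$ permutes the factors cyclically, then
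\[
\SN(\CC^{\boxtimes d}\rtimes\bZ/d,\Sigma)=\bigoplus_\phi\SN(\CC,\Sigma_\phi)_{\bZ/d}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The degrees of the edges of a homogeneous net are the transition functions of a cover, whose class is preserved by the relations. A net with a section of its cover is a net for the bicategory $\widetilde\CC$ with objects $\gamma\in\Gamma$ and categories of $1$-morphisms $\CC_{\gamma^{-1}\gamma'}$. So the trivial summand is $\SN(\widetilde\CC)_\Gamma$, and Lemma \ref{l:morita}(2),(3) applies.

(3) A net whose labels are pure tensors defines a cover, trivialised over each region, with a $\CC$-net on it. Conversely, trivialise $\Sigma_\phi$ over the faces of a cell decomposition, and project a net in general position. Label the crossings of different sheets by the interchange isomorphisms of $\boxtimes$. A change of trivialisation inserts circles labelled by elements of $\bZ/d$, so it has no effect. Both constructions respect the relations, as these are generated in small discs, and they are mutually inverse. Part (2) is the same argument for two sheets with different categories.
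\end{proof}

\section{Soergel bimodules and elliptic spaces}

\subsection{The categories $\CH$}\label{s:H} A \emph{datum} consists of a variety $X$, a group $\bW$ acting on it, an equivariant projection $\re:X\to\fa$ to a Euclidean space, and a set $\Phi\supset\Phi^+$ of roots. Each root $a$ has a reflection $s_a\in\bW$, whose fixed locus in $X$ has an equation $f_a$. We use three kinds.
\begin{itemize}
\item \emph{Linear.} Here $\fa$ is any Euclidean space, $X=\fa_\bC$, $\re$ is the real part, $\Phi$ is a root system (not necessarily spanning), and $f_a=a$. The group $\bW\subset\mathsf O(\fa)$ is finite, preserves $\Phi$ and contains the $s_a$.
\item \emph{Affine.} Here $X=T$, $\re(sq^{2x})=x$, and $\bW=P\rtimes S_N$, where $\mu\in P$ acts by $q^{2\mu}$. The roots are $a=x_i-x_j+n$, $n\in\bZ$, with $f_a=q^{2n}t_i-t_j$. Positivity is defined by the alcove $x_1>\dots>x_N>x_1-1$.
\item \emph{Parahoric.} Let $\fc\subset\fa$ be the closed chamber of a datum, where all positive roots are nonnegative. For $x\in\fc$, keep $X$, replace $\bW$ by the stabiliser $\bW_x$, and replace $\Phi$ by $\Phi_x=\{a\mid a(x)=0\}$.
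\end{itemize}
Let $\Omega\subset\bW$ be the stabiliser of $\Phi^+$ and let $R=\bC[X]$. Let $R_w$ be the bimodule of functions on the graph $t=wt'$, and $B_a=R\otimes_{R^{s_a}}R$. Define $\CH$ to be the full monoidal category of $R$-bimodules generated by the $B_a$, $a$ simple, and the $R_\omega$, $\omega\in\Omega$. The parahoric data give full subcategories $\CH_x\subset\CH$.

We shall also use induction and restriction bimodules for the rings $R^J$, where $J$ is a finite group generated by simple reflections. Give $X$ an invariant volume form $\varpi$ for its group law, and give $X/J$ the form $\Delta_J\varpi$, where $\Delta_J$ is the product of the $f_a$ over the positive roots of $J$. For any of our bimodules $B$, the fibre at a general point $t$ on the left splits as $\bigoplus_{t'}B_{t,t'}$ under the right action. We use the pivotal structure in which the bubble of $\psi\in\End(B)$ is
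\begin{equation}\label{e:bubble}
\tr(\psi)(t)=\sum_{t'}\tr(\psi,B_{t,t'})\,\mathrm{Jac}(t\mapsto t'),
\end{equation}
the Jacobian being taken for the chosen volume forms. Jacobians are multiplicative, so this defines a pivotal structure generically. It is defined without denominators because this is so on the generators: $R_w$ has dimension $\det w=\pm1$, and for $R^J\subset R$ we obtain the Frobenius structure with trace $f\mapsto\sum_{w\in J}w(f/\Delta_J)$.

\subsection{Completions} Let $C\subset X$ be an irreducible closed subvariety, for instance a point, and let $\widehat R_C$ be the completed local ring at its generic point. Let $D_C$ be the stabiliser of $C$ in $\bW$, $I_C$ its pointwise stabiliser, and $\Phi_C=\{a\mid f_a|_C=0\}$. Say that $w$ is \emph{positive at} $C$ if $w\Phi_C^+\subset\Phi^+$. Each coset of the Weyl group $W(\Phi_C)$ in $\bW$ has exactly one positive element.

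For $B\in\CH$, the module $\widehat R_C\otimes_RB$ is a finite sum of $(\widehat R_C,\widehat R_{C'})$-bimodules, with $C'\in\bW C$. Their summands form a pivotal bicategory $\widehat\CH$ with set of objects $\bW C$.

\begin{lemma}\label{l:local}
Up to sums and summands, the $1$-morphisms of $\widehat\CH$ are the products $B_{b_1}\cdots B_{b_l}\widehat R_w$, where $w$ is positive at some $C'\in \bW C$ and the $b_i$ are simple roots of $\Phi^+_{wC'}$.
\end{lemma}

\begin{proof}
Let $a$ be simple in $\Phi^+$. If $a\notin\Phi_C$, the completion of $B_a$ is $\widehat R\oplus\widehat R_{s_a}$, and $s_a$ is positive at $C$. If $a\in\Phi_C$, then $a$ is simple in $\Phi^+_C$. Positive elements carry simple roots of $\Phi_C^+$ to simple roots of $\Phi_{wC}^+$, so every $1$-morphism has the stated form.

Conversely, if $w$ is positive, only the first case occurs along a reduced expression of $w$, so $\widehat R_w$ occurs. Let $b$ be simple in $\Phi_C^+$. Choose a chamber of $\Phi$ which lies in the dominant chamber of $\Phi_C$ and has $\ker b$ as a wall. An element $w$ carrying it to $\fc$ is positive at $C$, and $wb$ is simple in $\Phi^+$. So $B_b=\widehat R_{w^{-1}}B_{wb}\widehat R_w$ occurs.
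\end{proof}

In particular, for a point $t$, the category $\widehat\CH(t,t)$ is the completion at $0$ of the category of the \emph{linear datum at} $t$, which is given by $I_t$ and $\Phi_t^+$ acting on the tangent space. Morphism spaces commute with completion. Hence being a summand of an object of a given additive category, and the splitting of a bounded complex, can be tested after completing at all points.

\begin{lemma}\label{l:complete}
\begin{enumerate}
\item Inserting functions at $p$ makes $\SN(\CH;\{p\})$ an $R$-module, and its tensor product with $\widehat R_t$ is $\SN(\widehat\CH;\{p\},t)$.
\item If $\bW$ is finite, $\SN(\CH)$ is an $R^\bW$-module, whose formation commutes with flat base change. Its base change to the completion of $R^\bW$ at $t$ is $\SN(\widehat\CH)=\SN(\widehat\CH(t,t))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix a graph with labelled edges and at least one vertex on each edge. Consider the labellings of its vertices, modulo moving functions inside regions. They form a finitely generated module over the tensor product of the rings of the regions. On its support, the points of adjacent regions are related by finitely many elements of $\bW$. So the module is finite over the ring of each region. Tensoring with $\widehat R_t$ at $p$ therefore splits it according to the points of the other regions, and the summands are the corresponding modules for $\widehat\CH$. The relations are $R$-linear maps between such modules, and the claim follows.

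(2) Elements of $R^\bW$ pass through all edges, and morphism spaces commute with flat base change. The last equality is Lemma \ref{l:morita}(2).
\end{proof}

\subsection{The elliptic spaces $\CE_C$} If $\bW$ is finite, let $\overline\SN(\CH)$ be the quotient of $\SN(\CH)$ by the images of the $\SN(\CH_x)$, for all $x\in\fc$ not fixed by $\bW$.

\begin{lemma}\label{l:support}
Let $\bW$ be finite and $t\in X$. If $\fa^{I_t}\neq\fa^\bW$, the completion of $\overline\SN(\CH)$ at $t$ is zero. Otherwise it is the completion at $0$ of $\overline\SN$ of the linear datum at $t$.
\end{lemma}

\begin{proof}
Take a fixed point of $\bW$ as the origin of $\fa$. Apply Lemma \ref{l:complete}(2) to $\CH$ and to each $\CH_x$, and move all points of $\bW t$ to $t$ by positive elements, using Lemma \ref{l:morita}(3). The subcategories so obtained are the parahoric subcategories of the linear datum at $t$ attached to $\Phi_t^+$-dominant vectors not fixed by $\bW$. All such vectors occur, since each is moved into $\fc$ by an element positive at $t$. If one of them is fixed by $I_t$, its subcategory is the whole category.
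\end{proof}

\begin{definition}
A \emph{flat} is a connected component $C$ of the fixed locus in $X$ of a finite subgroup of $\bW$. Let $\fn_C\subset\fa$ be the orthogonal complement of the affine subspace $\re(C)$. Let $\CS_C$ be the category of the linear datum $(\fn_C,I_C,\Phi_C^+)$, and put $\CE_C=\overline\SN(\CS_C)$.
\end{definition}

By Lemma \ref{l:support}, $\CE_C$ is supported at the origin, so completion does not change it. The exponential map identifies the formal neighbourhood of $C$ with the product of $C$ and the formal neighbourhood of $0$ in $\fn_C\otimes\bC$, compatibly with $\bW$. The group $\bW$ acts on $\bigoplus_C\bC[C]\otimes\CE_C$: on the summand of $C$, the element $w$ acts by transport of structure along the positive element of $wW(\Phi_C)$. By Lemma \ref{l:morita}(3), $I_C$ acts trivially on this summand.

For $x\in\fc$, put $c(x)=\codim\fa^{\bW_x}$. Let $\SN^{\le k}\subset\SN(\CH)$ be the sum of the images of the $\SN(\CH_x)$ with $c(x)\le k$.

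\begin{theorem}\label{t:decomp}
For a linear or affine datum, the filtration $\SN^{\le k}$ exhausts $\SN(\CH)$, and
\[
\SN^{\le k}/\SN^{\le k-1}\cong\bigoplus_C(\bC[C]\otimes\CE_C)_{D_C},
\]
where $C$ runs over the flats of codimension $k$ modulo $\bW$. In the affine case the summand of $C$ equals $(\CE_C)_{D_C}$.
\end{theorem}

\begin{proof}
\emph{Step 1: parahoric nets span.} Consider the nets which consist of a small circle around $p$, with one vertex, and a net in some $\CH_x$ outside it. They span an $R$-submodule of $\SN(\CH;\{p\})$. We claim that it is everything. This suffices, since the circle becomes a function when $p$ is forgotten.

It is enough to check the claim after tensoring with $\widehat R_t$, for every point $t$. Choose $w$ positive at $t$ with $x=\re(wt)\in\fc$. Then $I_{wt}\subset\bW_x$ and $\Phi_{wt}\subset\Phi_x$, so $\CH$ and $\CH_x$ have the same completed category at $wt$. In a net of $\SN(\widehat\CH;\{p\},t)$, insert two cancelling circles around $p$, labelled $\widehat R_w^{\pm1}$, with colour $wt$ between them. By Lemma \ref{l:morita}(1), the part outside the inner circle can be replaced by nets in $\widehat\CH_x(wt,wt)$. The claim follows from Lemma \ref{l:complete}(1).

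\smallskip

\emph{Step 2: restriction to a flat.} Complete along the orbit of a flat $C$. The category $\widehat\CH(C,C)$ is graded by $D_C/I_C$. By Lemma \ref{l:local}, its neutral part is the completion of $\bC(C)\otimes\CS_C$. Lemmas \ref{l:morita}(2), \ref{l:covers}(1) and \ref{l:complete}(2) give a map
\begin{equation}\label{e:local-res}
\SN(\widehat\CH)\longrightarrow(\bC(C)\otimes\CE_C)_{D_C},
\end{equation}
which is zero on the summands of nontrivial covers. For a net $\xi$ in $\CH$, let $\res_C(\xi)$ be the sum of the images under (\ref{e:local-res}) of all the colourings of the regions of $\xi$ by members of $\bW C$.

We check that the sum is finite. Assume that the regions are discs and that the $e$ edges are labelled by products of generators. Each label is supported on the graphs of finitely many elements of $\bW$. Let $\Xi$ be the finite set of products of at most $2e+2$ of these elements and their inverses. Fix the colour $C'$ of one region; this leaves finitely many nonzero colourings. Decompose the edges as in Lemma \ref{l:local}, and use the factors $\widehat R_w$ along a spanning tree of the dual graph to change every colour to $C'$. A term with trivial cover becomes a net in the neutral part. It is built from $B_b$ and $\widehat R_\omega$, where $b$ is simple in $\Phi_{C'}^+$, $\omega\in I_{C'}$ is positive, and $s_b,\omega\in\Xi$.

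Suppose that these $s_b$ and $\omega$ fix a nonzero vector of $\fn_{C'}$. Then they fix a nonzero dominant one. Indeed, saturate the set of the $b$ under the $\omega$. If some simple roots remain, take the sum of their fundamental coweights; if none remain, every fixed vector is dominant. So the term lies in a proper parahoric subcategory and contributes zero. We conclude:
\begin{equation}\label{e:contrib}
\text{$C'$ contributes only if it is a component of the fixed locus of a subset of $\Xi$.}
\end{equation}
There are finitely many such $C'$. The relations of $\SN(\CH)$ hold for each fixed colour of a point outside the disc in question, so $\res_C$ is well defined on $\SN(\CH)$.

\smallskip

\emph{Step 3: one parahoric.} Let $\CF_x$ be the set of flats with $\re(C)=\fa^{\bW_x}$. They have $I_C\subset\bW_x$ and $\Phi_C\subset\Phi_x$. They are finite in number and parallel, hence disjoint. For a net in $\CH_x$ we have $\Xi\subset\bW_x$. By (\ref{e:contrib}), only flats of codimension at most $c(x)$ contribute, and those of codimension $c(x)$ lie in $\CF_x$. In particular, $\res_C$ vanishes on $\SN^{\le k-1}$ if $\codim C=k$.

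For $C\in\CF_x$ and $a\in\Phi_x$, the function $f_a$ is either zero or invertible on $C$. So Step 2 can be carried out for $\CH_x$ over $\bC[C]$, without passing to $\bC(C)$. This gives an $R^{\bW_x}$-linear map
\begin{equation}\label{e:parahoric}
\overline\SN(\CH_x)\longrightarrow\Big(\bigoplus_{C\in\CF_x}\bC[C]\otimes\CE_C\Big)_{\bW_x}.
\end{equation}
By Lemma \ref{l:support}, both sides have zero completion at points which lie on no $C\in\CF_x$. At $t\in C$, the stabiliser in $\bW_x$ is $I_C$, both completions are $\widehat{\mathcal O}_{C,t}\otimes\CE_C$, and the map is the identity. Thus (\ref{e:parahoric}) is bijective. For $c(x)=k$ and $C\in\CF_x$, its inverse defines
\[
\ind_x:\bC[C]\otimes\CE_C\longrightarrow\SN^{\le k}/\SN^{\le k-1}.
\]
The images of these maps span the target.

\smallskip

\emph{Step 4: conjugate parahorics.} Every flat has a conjugate in some $\CF_x$: move a general point of $\re(C)$ into $\fc$. Suppose that $C\in\CF_x$ and $wC\in\CF_y$. We claim that $\ind_y\circ w=\ind_x$. We have $w\bW_xw^{-1}=\bW_y$, and after modifying $w$ by an element of $\bW_x$ we may assume that $w\Phi_x^+=\Phi_y^+$. Then $w$ transports $\CH_x$ to $\CH_y$, and we must show that a net in $\CH_x$ and its transport have the same class in $\SN(\CH)$.

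Let $F_a=[B_a\to R]$ be the multiplication map, with $B_a$ in degree $0$; its only cohomology is $R_{s_a}$. For a reduced expression $w=s_{a_1}\cdots s_{a_l}\omega$, put $F_w=F_{a_1}\cdots F_{a_l}R_\omega$. For the Soergel bimodules of a finite Weyl group, the $F_a$ are invertible and satisfy the braid relations in the homotopy category \cite{Ro}.

Complete at a point $t$. If $a\notin\Phi_t$, then $F_a\simeq\widehat R_{s_a}$. Write $w=w'w''$ with $w'\in W(\Phi_t)$ and $w''$ positive at $w^{-1}t$. Then $F_w$ becomes the complex of an expression for $w'$, times $\widehat R_{w''}$. This expression is reduced, since it has one letter for each root of $\Phi_t^+$ made negative by $w^{-1}$. So the completion of $F_w$ is invertible and depends only on $w$.

Let $a\in\Phi_x$ be simple and $\omega\in\Omega\cap\bW_x$. Then $wa$ is simple, $ws_a=s_{wa}w$ is longer than $w$, and $w\omega w^{-1}\in\Omega$. Hence, after completion,
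\[
F_wF_aF_w^*\simeq F_{wa},\qquad F_wR_\omega F_w^*\simeq R_{w\omega w^{-1}}.
\]
Moreover $B_a[1]$ is the cone of a generator of the cyclic $R$-module $\Hom(R,F_a[1])$, and over a local ring a generator is unique up to a unit. So also $F_wB_aF_w^*\simeq B_{wa}$ after completion.

Since splitting is tested on completions, $F_w$ is invertible in $K^b(\CH)$, and $F_wBF_w^*$ is homotopy equivalent to its $H^0$ for every $B\in\CH_x$. As $F_w$ has cohomology $R_w$, taking $H^0$ identifies conjugation by $F_w$ on $\CH_x$ with transport by $w$, as a monoidal functor. The dimensions of $F_w$ are $\det w$. The claim follows from Lemma \ref{l:morita}(3) for $K^b(\CH)$ and Lemma \ref{l:signs}(1).

\smallskip

\emph{Step 5: conclusion.} We have obtained a surjection from $\bigoplus_C(\bC[C]\otimes\CE_C)_{D_C}$ onto $\SN^{\le k}/\SN^{\le k-1}$. By Step 3, its composite with the maps $\res_C$ is the direct sum of the natural maps
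\[
(\bC[C]\otimes\CE_C)_{D_C}\longrightarrow(\bC(C)\otimes\CE_C)_{D_C}.
\]
It remains to see that these are injective. In the linear case $D_C$ is finite and this is clear.

In the affine case $C$ is a coset of a subtorus. The translations in $D_C$ have finite index, are Zariski dense in this subtorus, and act trivially on $\CE_C$. So the source is $(\CE_C)_{D_C}$. Choose torus coordinates on $C$, expand rational functions as iterated Laurent series, and take the constant term. This functional on $\bC(C)$ is translation invariant and sends $1$ to $1$. Its average over the finite quotient of $D_C$ gives a left inverse.
\end{proof}

\section{The annular category}\label{s:annular}

In this section $\CH$ is the category of the affine datum, $R=\bC[T]$ and $Z=R^{S_N}$.

\subsection{Verma modules} Let $\CM$ have the objects of $\CA$, and let $\Hom_\CM(Y,Y')$ be the skein module of $[0,1]^2\times S^1$ with an end $Y$ at the bottom and an end $Y'$ at the top. Juxtaposition in the horizontal direction and the duals of $\CA$ make $\CM$ pivotal, and
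\begin{equation}\label{e:fibre}
\Sk_N(\Sigma\times S^1)=\SN(\CM).
\end{equation}
Indeed, triangulate $\Sigma$. By general position, both sides are spanned by the choices of an object for each edge and a morphism of $\CM$ for each triangle. On both sides, the relations move a morphism across an edge or a strand across a vertex.

Fill in the left boundary by a cylinder whose core is coloured by a Verma module $M$. Then $f\in\Hom_\CM(Y,Y')$ gives $f_M:M\otimes Y\to M\otimes Y'$. This identifies $\Hom_\CM(\one,Y)$ with $\Hom_{U_q}(Y^*,U^{\mathrm{lf}})$, where $U^{\mathrm{lf}}$ is the locally finite part of the simply-connected quantum group, see \cite{BBJ,VY}. In particular $\End_\CM(\one)=Z$, and $Z$ acts on the Verma module of highest weight $\lambda-\rho$ by evaluation at $t=q^{2\lambda}$. Each morphism space is a $Z$-bimodule. Separation of variables \cite{JL1} and the theorem that Verma annihilators are centrally generated \cite{JL2} (see \cite{VY} for our $q$) say the following about the left action.
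\begin{itemize}
\item[(J1)] $\Hom_\CM(Y,Y')$ is free over $Z$, of rank $\sum_\mu\dim Y[\mu]\dim Y'[\mu]$, the sum being over weight spaces.
\item[(J2)] If $M$ has central character $\fm\subset Z$, then $f_M=0$ if and only if $f\in\fm\Hom_\CM(Y,Y')$.
\end{itemize}

Let $\theta\in\End_\CM(V)$ be the strand which winds once around $S^1$. For very general $\lambda$, the module $M\otimes V$ is a sum of Verma modules with parameters $q^{2\epsilon_i}t$, where the $\epsilon_i$ are the weights of $V$. We scale $\theta$ so that it acts on the $i$-th one by $t_i$. On $V^{\otimes k}$, let $\tau_i$ be $q^{1/N}$ times the $i$-th braiding, and let $y_i$ be $q^{2(i-1)/N}$ times $\theta$ on the $i$-th factor. They satisfy the affine Hecke relations, with $(\tau_i-q)(\tau_i+q^{-1})=0$ and $\tau_iy_i\tau_i=y_{i+1}$. By quantum Schur--Weyl duality, $\End_\CM(V^{\otimes k})$ is spanned by $V$-coloured tangles. These obey the HOMFLYPT relation, so the usual spanning set for annular tangles \cite{BSW} gives:
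\begin{itemize}
\item[(H)] $\End_\CM(V^{\otimes k})$ is spanned, as a $Z$-bimodule, by the $y^m\tau_w$ with $m\in\bZ^k$ and $w\in S_k$.
\end{itemize}
By (H), (J1) and (J2), the algebra $L=\End_\CM(V)$ is $Z[t_1]=R^{S_{N-1}}$. An element $z\in Z$ acts on the left by $z(t)$ and on the right by $z(q^{2\epsilon_1}t)$. Taking $z=t_1+\dots+t_N$ shows that $L$ is generated by $1$ as a bimodule.

\begin{proposition}\label{p:kappa}
There is a fully faithful monoidal functor $\kappa$ from $\CM$ to $Z$-bimodules with $\kappa(V)=L$.
\end{proposition}

\begin{proof}
Let $\iota_k:S^kV\to V^{\otimes k}$ be the inclusion of the symmetric power. Composition with $\iota_k$ gives a map
\[
L^{\otimes_Z k}\longrightarrow\Hom_\CM(S^kV,V^{\otimes k}).
\]
It is surjective by (H). The weights of $S^kV$ have multiplicity one, so both sides are free of rank $N^k$, and the map is bijective. Thus $\End_\CM(V^{\otimes k})$ acts on $L^{\otimes k}$ by bimodule maps. The actions are compatible with tensor products, since $\iota_{k+l}$ factors through $\iota_k\otimes\iota_l$. On polynomials in the $y_i$,
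\begin{equation}\label{e:DL}
\tau_if=q\,s_if+(q-q^{-1})\,y_{i+1}\frac{f-s_if}{y_{i+1}-y_i}.
\end{equation}

Let $\varepsilon:\one\to V^{\otimes N}$ be the inclusion of the top exterior power. The polynomials on which $\tau_1,\dots,\tau_{N-1}$ act by $-q^{-1}$ are the symmetric multiples of $\eta=\prod_{i<j\le N}(y_j-q^2y_i)$. Hence $\eta$ generates the rank one summand $\Hom_\CM(S^NV,\one)$ of $L^{\otimes N}$, on which the two actions of $Z$ agree. Define $\kappa(\varepsilon):Z\to L^{\otimes N}$ by $1\mapsto\eta$.

The split injections $1\otimes\varepsilon^{\otimes j}$ identify each nonzero $\Hom_\CM(V^{\otimes k},V^{\otimes l})$ with a summand of the endomorphisms of a larger tensor power. So $\kappa$ extends uniquely to a functor commuting with $V\otimes-$. In $\CA$ we have $q^{-1}\tau_1\cdots\tau_N(\varepsilon\otimes1)=1\otimes\varepsilon$, and $\kappa$ commutes with $-\otimes V$ provided that $\kappa(\varepsilon)$ satisfies the same identity. On the generator $1\in L$, this reads
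\[
q^{-1}\tau_1\cdots\tau_N\,\eta(y_1,\dots,y_N)=q^{1-N}\eta(y_2,\dots,y_{N+1}).
\]
By the braid relations, $\tau_2,\dots,\tau_N$ act on the left side by $-q^{-1}$. By degree, it is a scalar multiple of $\eta(y_2,\dots,y_{N+1})$. To find the scalar, work modulo monomials whose sorted exponents are lower in the dominance order. Then (\ref{e:DL}) gives $\tau_iy^m\equiv q^{-1}y^{s_im}$ if $m_i>m_{i+1}$, and $\tau_iy^m=qy^m$ if $m_i=m_{i+1}$. So the scalar is $q^{-1}\cdot q^{1-N}\cdot q$, as required. Hence $\kappa$ is monoidal.

By rigidity, it suffices to prove that $f\mapsto\kappa(f)(1)$ maps $\Hom_\CM(\one,V^{\otimes k})$ bijectively onto the set of elements of $L^{\otimes k}$ which commute with $Z$. Both modules are torsion-free of rank $\dim V^{\otimes k}[0]$, so we may assume that $N\mid k$. The map is then $f\mapsto f\circ\nu$, where $\nu$ generates $\Hom_\CM(S^kV,\one)$.

Let $\fm\subset Z$ be maximal, and let $M$ be a simple Verma module with central character $\fm$; take $\lambda$ with antidominant real part. By (J2), $\nu_M$ is nonzero, hence surjective. If $f\ne0$ modulo $\fm$, then $f_M\ne0$, so $f_M\nu_M\neq0$, and $f\nu\neq0$ modulo $\fm$. Thus our map into $L^{\otimes k}$ is injective modulo every $\fm$, and its image is a direct summand. Having the full rank, the image contains all elements which commute with $Z$.
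\end{proof}

\subsection{Comparison with $\CH$} Let $\CK$ be the pivotal bicategory with objects $R$ and $Z$ generated by $\CH$, ${}_ZR_R$ and ${}_RR_Z$, as in section \ref{s:H}. The bimodule $L$ is a summand of ${}_Z(R_\omega)_Z$ for a generator $\omega$ of $\Omega$. So $\kappa$ takes values in $\CK(Z,Z)$.

\begin{proposition}\label{p:morita}
$\Sk_N(\Sigma\times S^1)\cong\SN(\CH)$.
\end{proposition}

\begin{proof}
(a) \emph{The functor $\kappa$ is pivotal.} Two pivotal structures on $\CM$ differ by a monoidal automorphism of the identity. It is determined by its value on $V$, which is a unit $c\theta^m$ of $L$. By (\ref{e:bubble}),
\[
\tr(\theta^m)=q^{1-N}\sum_it_i^m\prod_{j\neq i}\frac{q^2t_i-t_j}{t_i-t_j}.
\]
This equals $[N]$ if $m=0$ and is unbounded otherwise. Since $\tr(c\theta^m)=\dim V=[N]$, we get $c\theta^m=1$.

(b) \emph{$\CK(R,R)=\CH$.} We need only show that $R\otimes_ZR\in\CH$. Its completion at $t$ is a sum of bimodules $(\widehat R\otimes_{\widehat R^J}\widehat R)\widehat R_w$, where $w$ is positive and $J$ is the stabiliser of $t$ in $S_N$. The group $J$ is generated by the reflections in the simple roots of $\Phi_t^+$ which vanish at $0\in\fc$. The first factor is the Soergel bimodule of its longest element, so Lemma \ref{l:local} applies.

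(c) \emph{$\CK(Z,Z)=\kappa(\CM)$, up to summands.} Call $t$ regular if its coordinates are distinct; then $\widehat Z_t=\widehat R_t$. Write $i\sim j$ if $t_i/t_j\in q^{2\bZ}$. Suppose that $t'=q^{2\mu}t$ is regular, and that $|t_i|>|t_j|$ implies $|t_i'|>|t_j'|$ whenever $i\sim j$. Represent $\mu$ by a vector of nonnegative integers. Go from $t$ to $t'$ by steps $q^{2\epsilon_i}$, raising one coordinate after another in decreasing order of $|t'_i|$. After each step the raised coordinate differs from all the others, so the corresponding piece of the completion of $L$ is free of rank one on the right. Hence a completed power of $L$ has the summand $Y(t,t')=\widehat R_t$, regarded as a $(\widehat Z_t,\widehat Z_{t'})$-bimodule by means of $\mu$.

For regular $t$, our condition says that $\mu$ is positive at $t$. So we obtain every $\widehat R_w$ with $w$ positive between regular points. A simple root $b$ of $\Phi^+_{t'}$ corresponds to two coordinates $i\sim j$ which are consecutive in their class. If we choose $t$ with $t_i=t_j$ and no other coincidence, then $Y(t,t')^*Y(t,t')=B_b$. By (b) and Lemma \ref{l:local}, the completion of $\kappa(\CM)$ contains all completed $1$-morphisms between regular points. For arbitrary $t$, the identity $\widehat Z_t$ is a summand of $Y(t,t')Y(t,t')^*$, so it contains all the others too. This proves (c).

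(d) \emph{Lemma \ref{l:morita}(2) applies to both objects.} For inner colour $R$, the bubble of $\Delta_{S_N}$ is $N!$. The bubbles with inner colour $Z$ span an ideal of $R$. Every $t$ is joined to a regular point by an invertible $\widehat R_w$, so the completion of this ideal at $t$ contains a unit.

Therefore $\SN(\CM)=\SN(\CK)=\SN(\CH)$, and we conclude by (\ref{e:fibre}).
\end{proof}

Together with Theorem \ref{t:decomp}, this proves (\ref{e:decomp}).

\section{$\mathbf{S_n}$}\label{s:sym}

Let $\CS_n$ be the category of the linear datum given by $S_n$ acting on $\bR^n$, and let now $R=\bC[x_1,\dots,x_n]$. Give the $x_i$ degree $1$ and the generator of $B_a$ degree $-\frac12$. Then cups and caps have degree $0$, and $\SN(\CS_n)$ is graded.

\begin{proposition}\label{p:hua}
Orientation-preserving diffeomorphisms of $\Sigma$ act trivially on $\SN(\CS_n)$, and its graded dimension is
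\[
\sum_{\mu\vdash n}\frac{v^{(1-g)(\sum_i\mu_i^2-n)}}{\prod_i(v)_{\mu_i-\mu_{i+1}}}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{l:morita}(2), we may use the bicategory of singular Soergel bimodules. Its objects are the compositions $\mu$ of $n$, with rings $R^\mu=R^{S_\mu}$. For $f\in R^\mu$, let $[\mu;f]$ be the net without edges, of colour $\mu$, which carries the function $f$.

We first find its degree. Let $\ell=\deg\Delta_{S_\mu}=\frac12(\sum\mu_i^2-n)$. Insert the bubble of $\Delta_{S_\mu}/|S_\mu|$ and expand it. We obtain a net in $\CS_n$ whose $2g$ edges are labelled by the Frobenius algebra $R\otimes_{R^\mu}R$. The unit of this algebra has degree $\ell/2$ and the comultiplication has degree $-\ell/2$, so the $4g$-valent vertex has degree $(1-2g)\ell$. Therefore
\begin{equation}\label{e:degree}
\deg[\mu;f]=\deg f+(2-2g)\ell.
\end{equation}

\emph{Upper bound.} Fix a total order on partitions which refines dominance. Let $G^{\ge\mu}$ and $G^{>\mu}$ be spanned by the nets having a region coloured by a partition $\ge\mu$, respectively $>\mu$.

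By \cite{Wi}, the split Grothendieck groups of singular Soergel bimodules form the Schur algebroid. After extending scalars to the fraction field, this is the category of the permutation modules $M^\mu$ of the Hecke algebra. Let $\mu$ be a partition. By Young's rule, $\End(M^\mu)$ is spanned by the identity and by maps which factor through $M^{\mu'}$ with $\mu'>\mu$. By the Krull--Schmidt theorem, every indecomposable $1$-endomorphism of $\mu$ other than the identity is therefore a summand of a composite through some $\mu'>\mu$. For the same reason, the identity of a composition is a summand of a composite through its rearrangement as a partition. With Lemma \ref{l:morita}(1), this shows that $G^{\ge\mu}/G^{>\mu}$ is spanned by the $[\mu;f]$. These nets are fixed by diffeomorphisms, which proves the first assertion.

Let $p_i(z)$ be the monic polynomial whose roots are the variables of the $i$-th block. Moving one variable $x$ from block $i+1$ to block $i$ gives a composition whose rearrangement is larger than $\mu$. By (\ref{e:bubble}), the corresponding bubble with the function $x^m$ is
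\[
\pm\sum_{p_{i+1}(x)=0}x^m\,p_i(x)/p_{i+1}'(x),\qquad m\ge0.
\]
These are the coefficients of the negative powers of $z$ in $p_i/p_{i+1}$. Modulo the ideal that they generate, $p_i=r_ip_{i+1}$ with $r_i$ monic of degree $\mu_i-\mu_{i+1}$. So $G^{\ge\mu}/G^{>\mu}$ is a quotient of the polynomial ring $Q_\mu$ on the coefficients of the $r_i$. The graded dimension of $Q_\mu$ is $\prod_i(v)_{\mu_i-\mu_{i+1}}^{-1}$.

\emph{Lower bound.} Let $\lambda$ be the transpose of $\mu$, and let $t\in\bC^n$ take distinct values $u_j$ with multiplicities $\lambda_j$. Complete at $t$, as in Lemma \ref{l:complete}(2). An object of the completed bicategory is a distribution of the coordinates of $t$ among the blocks of a composition. Call it singular if some block contains a repeated value.

By Lemma \ref{l:morita}(2), the completed net space is that of the completed Soergel category of $S_\lambda$. Killing the $B_a$ and the maximal ideal gives a pivotal functor from this category to vector spaces. We obtain a functional $\ev_t$ on $\SN(\CS_n)$, which is a sum over colourings. A net with a singular region contributes zero. Indeed, Lemma \ref{l:morita}(1),(2) turns it into nets whose edges are composites through that singular object, and these lie in the tensor ideal generated by the $B_a$.

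A nonsingular distribution for a partition $\mu'$ is a matrix of zeros and ones with row sums $\mu'$ and column sums $\lambda$. There is none if $\mu'>\mu$, so $\ev_t$ kills $G^{>\mu}$. If $\mu'=\mu$ there is exactly one, and for it $r_i=\prod_{\lambda_j=i}(z-u_j)$. This object is equivalent to the one of colour $(1^n)$ at $t$, so $\ev_t[\mu;f]$ is a nonzero multiple of the value of $f$ there. As the $u_j$ vary, these points are Zariski dense in the spectrum of $Q_\mu$. Hence $G^{\ge\mu}/G^{>\mu}=Q_\mu$, with the shift (\ref{e:degree}).
\end{proof}

Let $\CE_n(\Sigma)$ be the elliptic space of the flat $x_1=\dots=x_n$.

\begin{corollary}\label{c:kac}
The graded dimension of $\CE_n(\Sigma_g)$ is $v^{1+n(g-1)}A_{g,n}(v^{-1})$. In particular, $\dim\CE_n(\Sigma_g)=a_n(g)$.
\end{corollary}

\begin{proof}
The flats for $S_n$ are indexed, up to conjugacy, by the partitions $\lambda$ of $n$. By Lemma \ref{l:covers}(2), $\bC[C]\otimes\CE_C=\bigotimes_j(\bC[x]\otimes\CE_{\lambda_j})$, and $D_C/I_C$ permutes equal parts. The induction maps of Theorem \ref{t:decomp} preserve degrees. So there is an isomorphism of bigraded spaces
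\[
\bigoplus_{n\ge0}\SN(\CS_n)\cong\Sym\Big(\bigoplus_{n\ge1}\bC[x]\otimes\CE_n\Big).
\]
Now compare Proposition \ref{p:hua} with (\ref{e:hua}), in which $z$ is replaced by $v^{g-1}z$.
\end{proof}

\section{$\mathbf{SL(N)}$}

\subsection{The flats} We return to the affine datum. If $t$ maps to $(s,h)$ under (\ref{e:pairs}), then $I_t$ maps isomorphically onto the stabiliser of $(s,h)$ in $S_N$. The roots in $\Phi_t$ correspond to the pairs $i\neq j$ with $s_i=s_j$ and $h_i=h_j$. So we may classify the flats by their images in $T_c\times T_c^\vee$.

Regard $(s,h)$ as a multiset of $N$ points $(s_i,h_i)$, up to a common rotation of the second coordinates. The rotations which preserve the multiset form a cyclic group, of order $d$ say. Let it have $k$ orbits on the distinct points, with multiplicities $\lambda_1,\dots,\lambda_k$ and first coordinates $\sigma_1,\dots,\sigma_k$. Then $\lambda$ is a partition of $N/d$, and we call $(d,\lambda)$ the \emph{type}. The elliptic pairs are those with $k=1$.

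The second coordinates of the orbits vary freely. The first ones satisfy $\prod\sigma_j^{d\lambda_j}=1$. This locus has $d\gcd(\lambda)$ components, distinguished by the root of unity $\prod\sigma_j^{\lambda_j/\gcd(\lambda)}$, which depends only on the multiset. Hence:
\begin{equation}\label{e:count}
\text{there are $d\gcd(\lambda)$ conjugacy classes of flats of type $(d,\lambda)$.}
\end{equation}
For such a flat, $W(\Phi_C)=(S_\lambda)^d$ and $I_C=(S_\lambda)^d\rtimes\bZ/d$. Modulo translations and $W(\Phi_C)$, the group $D_C$ is $\prod_n(\bZ/d)\wr S_{m_n(\lambda)}$. It rotates each orbit separately and permutes the orbits of equal multiplicity.

\begin{lemma}\label{l:flat}
If $C$ has type $(d,\lambda)$, then
\[
(\CE_C)_{D_C}\cong\bigoplus_{\phi:\pi_1\Sigma\twoheadrightarrow\bZ/d}\ \bigotimes_{n\ge1}\Sym^{m_n(\lambda)}\CE_n(\Sigma_\phi).
\]
\end{lemma}

\begin{proof}
Consider the linear datum given by $I_C$ and $\Phi_C^+$ on the whole of $\bR^N$. Its elliptic quotient is $\bC[z_1,\dots,z_k]\otimes\CE_C$, where $z_j$ is the average of the coordinates in the $j$-th orbit. Its category is $\CS_\lambda^{\boxtimes d}\rtimes\bZ/d$, with $\CS_\lambda=\boxtimes_j\CS_{\lambda_j}$. The generator of $\bZ/d$ may have dimension $-1$, but Lemma \ref{l:signs}(2) allows us to ignore this. Apply Lemma \ref{l:covers}(3).

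If the image of $\phi$ is a proper subgroup $\Gamma$, its summand comes from $\CS_\lambda^{\boxtimes d}\rtimes\Gamma$. This is the parahoric subcategory of a general vector fixed by $(S_\lambda)^d\rtimes\Gamma$, so the summand vanishes in the elliptic quotient. If $\phi$ is surjective, only the parahoric subcategories of vectors fixed by $\bZ/d$ contribute to its summand. They are the $\CC^{\boxtimes d}\rtimes\bZ/d$ with $\CC$ parahoric in $\CS_\lambda$. Using Lemma \ref{l:covers}(2) and setting $z_j=0$, we find that
\[
\CE_C=\bigoplus_{\phi\text{ surjective}}\Big(\bigotimes_j\CE_{\lambda_j}(\Sigma_\phi)\Big)_{\bZ/d}.
\]
The rotation of the $j$-th orbit acts on the $j$-th factor by a deck transformation, hence trivially by Proposition \ref{p:hua}. The symmetric groups permute the factors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
There are $J_{2g}(d)$ surjections $\phi$, and each $\Sigma_\phi$ has genus $g_d$. Substitute (\ref{e:count}), Lemma \ref{l:flat} and Corollary \ref{c:kac} into (\ref{e:decomp}).
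\end{proof}

\subsection{$\mathbf{g=1}$} Here every $a_n(g_d)$ is $1$, so (\ref{e:main}) becomes $\sum_{d\mid N}dJ_2(d)\sum_{\lambda\vdash N/d}\gcd(\lambda)$. We have $\gcd(\lambda)=\sum_{e\mid\gcd(\lambda)}J_1(e)$ and $\sum_{de=m}dJ_2(d)J_1(e)=J_3(m)$. So the dimension is $\sum_{m\mid N}J_3(m)\,p(N/m)$, where $p$ counts partitions. This is the formula of \cite{GJV}.

\subsection{$\mathbf{N=2}$} The types $(1,(1,1))$, $(1,(2))$ and $(2,(1))$ contribute $1$, $2g$ and $2(2^{2g}-1)$. The total is $2^{2g+1}+2g-1$, as in \cite{GM,DW}.

\subsection{$\mathbf{N=3}$} The contributions are listed in Table \ref{t:SL3}. Their sum is $3^{2g+1}+6g^2-2g-2$, which proves Corollary \ref{c:sl3}. For $g\ge2$, the number in Conjecture \ref{conj} is the sum with the second row omitted.

\begin{table}[h]
\caption{Flats for $\SL(3)$\label{t:SL3}}
\begin{tabular}{|c|c|c|c|c|}
\hline
Type &$\dim C$ &$I_C$ &Classes &$\dim(\CE_C)_{D_C}$\\
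\hline\hline
$(1,(1,1,1))$ &$2$ &$1$ &$1$ &$1$\\
\hline
$(1,(2,1))$ &$1$ &$S_2$ &$1$ &$g$\\
\hline
$(1,(3))$ &$0$ &$S_3$ &$3$ &$2g^2-g$\\
\hline
$(3,(1))$ &$0$ &$\bZ/3$ &$3$ &$3^{2g}-1$\\
\hline
\end{tabular}
\end{table}

\subsection{$\mathbf{N=4}$} The terms with $d=1,2,4$ give
\[
\dim\Sk_4(\Sigma_g\times S^1)=\big(4a_4(g)+3g^2+g+1\big)+2(4^g-1)(4g-1)+4(16^g-4^g).
\]
The first values for $N\le4$ are in Table \ref{t:values}.

\begin{table}[h]
\caption{The dimension of $\Sk_N(\Sigma_g\times S^1)$\label{t:values}}
\begin{tabular}{|c|c|c|c|}
\hline
&$g=1$ &$g=2$ &$g=3$\\
\hline\hline
$N=2$ &$9$ &$35$ &$133$\\
\hline
$N=3$ &$29$ &$261$ &$2233$\\
\hline
$N=4$ &$75$ &$1273$ &$17925$\\
\hline
\end{tabular}
\end{table}

\end{document}
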